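# Instance-Optimal Estimation in Shape-Constrained Functional Regression

Claude

*Autonomous unpublished manuscript*

## Abstract

Functional regression models often contain several coefficient functions with different shape restrictions, and correlated covariates couple their estimates. A pointwise theory is developed for constrained least squares with any number of monotone, convex or higher-order convex coefficients. It covers sparsely observed functional responses with pre-whitening, and scalar-on-function regression with covariates of Brownian roughness. Without a smoothing parameter, the estimator is shown to be optimal up to a constant at every true function, every point and every sample size. Each coefficient attains the accuracy available to an oracle that knows all the others. No logarithmic factor is lost, and no smoothness beyond the constraint is assumed. The joint limit distribution is also obtained. Coefficients with different rates are asymptotically independent, and their noise levels are given by Schur complements. These results rest on a multiscale Marshall inequality for coupled constraints of arbitrary orders.

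## 1 Introduction

Functional regression describes the effects of covariates through coefficient functions, which are often known to be monotone or convex. Ghosal, Ghosh, Urbanek, Schrack and Zipunnikov (2022), extending Wang and Ghosh (2012), impose such restrictions through Bernstein polynomials. They give consistency results and report gains in simulations. Their work leaves open how accurate a constrained coefficient is, what its distribution is, and how the order of the basis should be chosen.

Most pointwise theory concerns one directly observed function. Monotone least squares adapts to the true function (Cator, 2011), and its global instance-specific risk is described by Shang (2026). For convex regression, Cai and Low (2015) introduced a benchmark for each individual function and attained it with a specially constructed estimator. Convex least squares has been analyzed under particular local assumptions (Groeneboom, Jongbloed and Wellner, 2001; Chen and Wellner, 2016). The limit theory of Balabdaoui and Wellner (2007) for higher orders relied on a conjecture about spline interpolation. Peng (2026) gives a general perturbation framework for sup-norm rates.

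Less is known about coupled functions. Mammen and Yu (2007) treat additive monotone models, where the components have different arguments and decouple asymptotically. Groeneboom, Maathuis and Wellner (2008) obtain a coupled limit for the particular structure of competing risks. In functional regression all coefficients share one argument and the coupling is arbitrary. Even with kernel methods, coefficients of different smoothness call for special procedures (Fan and Zhang, 1999).

In this article, we prove that constrained least squares attains the function-by-function benchmark for each coefficient, under any nonsingular coupling and any mixture of orders (Theorem 2). We then find the joint limit law (Theorem 3) and confidence intervals that need no nuisance estimates.

The main tool is Theorem 1, a local, vector-valued counterpart of the inequalities of Marshall (1970) and Dümbgen, Rufibach and Wellner (2007). Its reduction to linear spline projectors follows Wang and Shen (2012) and Lebair and Shen (2015). The latter use the theorem of Shadrin (2001), which concerns a single spline space. Here each component has its own knots, and a bound is needed in a norm that is finite for white noise. We obtain it by the scaling method of Simon (1997) and a Liouville theorem for coupled splines.

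Section 2 presents the models and results, and Section 3 discusses their scope. The proofs are in Appendices A–C.

## 2 Methodology

### 2.1 Modeling Framework

Let $\beta=(\beta_1,\dots,\beta_p)^T$ be functions on $[0,1]$. We observe $n$ i.i.d. subjects with
$$Y_i=\eta_i(\beta)+\epsilon_i,\tag{1}$$
where $\eta_i$ takes one of two forms.

#### Functional Response (Model I)

Subject $i$ is seen at random times $T_{i1},\dots,T_{im}$, with $m$ fixed and covariates $X_{il}\in\mathbb R^p$. We put
$$\eta_i(b)=\big(X_{il}^Tb(T_{il})\big)_{l\le m}.$$
This covers function-on-scalar regression and the concurrent model. Errors may be dependent within a subject. A weight matrix $\Lambda_i$, such as an inverse working covariance, provides pre-whitening.

#### Scalar Response (Model II)

The covariate is a $p$-variate curve with $X_i(0)=0$. We put $\Lambda_i=1$ and
$$\eta_i(b)=\int_0^1b^TdX_i=b(1)^TX_i(1)+\int_0^1X_i(t)^T\varphi(t)\,dt,\qquad \varphi=-b'.$$
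This is scalar-on-function regression with slope $\varphi$, with the end value $X_i(1)$ included as a scalar covariate.

### 2.2 Shape Constrained Least Squares

#### Constraints

A function is *$k$-convex* if its $(k-1)$th derivative is nondecreasing. That derivative is taken right-continuous. Let $\mathcal F_j$ be the class of $k_j$-convex functions whose $(k_j-1)$th derivative lies in a fixed bounded interval $[L_j^-,L_j^+]$. With $k=k_j$, its members are
$$b(t)=P(t)+\frac{L_j^-t^{k-1}}{(k-1)!}+\int_{[0,1]}\frac{(t-s)_+^{k-1}}{(k-1)!}\,\mu(ds),\tag{2}$$
where $\deg P\le k-2$ and $\mu\ge0$ has mass $L_j^+-L_j^-$. Put $\mathcal F=\prod_j\mathcal F_j$.

Orders one and two give monotonicity and convexity. Changes of sign and the choice of $L_j^\pm$ give combinations such as increasing and concave. In Model II, monotone and convex slopes correspond, up to sign, to orders two and three.

Let
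$$Q_n(b)=\frac1{2n}\sum_{i=1}^n\{Y_i-\eta_i(b)\}^T\Lambda_i\{Y_i-\eta_i(b)\}.$$
The estimator is any measurable $\hat\beta\in\mathcal F$ with
$$Q_n(\hat\beta)\le\inf_{\mathcal F}Q_n+n^{-4}.\tag{3}$$
We use the following conditions.

**(H1)** In Model I, the covariates are bounded. The matrix $\Lambda_i$ is symmetric, is a function of the design $(T_i,X_i)$, and has eigenvalues bounded away from $0$ and $\infty$. Each $T_{il}$, and each pair $(T_{il},T_{il'})$ with $l\ne l'$, has a bounded density. Given the design, $\epsilon_i$ has mean zero and bounded moments of each order.

**(H2)** In Model II, every $k_j\ge2$ and $X_i$ is a centered continuous Gaussian process. The error is independent of $X_i$, with mean zero and finite moments of all orders.

**(H3)** We have $E\{\eta_i(u)^T\Lambda_i\eta_i(v)\}=\langle\Gamma u,v\rangle$, where
$$(\Gamma u)(t)=\Sigma(t)u(t)+\int_0^1\Xi(t,s)u(s)\,ds.$$
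The matrix functions $\Sigma$ and $\Xi$ are Lipschitz, and $\langle\Gamma u,u\rangle\ge c\|u\|_2^2$ for some $c>0$.

In Model I, (H3) holds if the joint density of the times and the functions $E(\Lambda_{i,ll'}X_{il}X_{il'}^T\mid T_i)$ are Lipschitz, and $\Sigma(t)$ is positive definite. In Model II, it holds for nondegenerate Brownian motions and for Ornstein–Uhlenbeck processes started at zero.

#### Stability of the constrained fit

For $g=dG$ with $G:[0,1]\to\mathbb R^p$ continuous, write $g(I)$ for the increment of $G$ over an interval $I$. Thus $g(I)=\int_Ig$ when $g$ is a function. Put $\langle g,v\rangle=\int v^TdG$ and
$$\Pi(g)=\operatorname*{argmin}_{b\in\mathcal F}\ \tfrac12\langle\Gamma b,b\rangle-\langle g,b\rangle .$$
With $I\vee J$ denoting the convex hull of two intervals, define
$$d(I,J)=\frac{|I\vee J|^2}{|I||J|},\qquad \|g\|_{\alpha,I_0}=\sup_I\frac{|g(I)|}{|I|^{1/2}d(I,I_0)^\alpha}.$$
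This norm discounts intervals that differ from $I_0$ in position or in scale.

**Theorem 1.** *Let $\Gamma$ be as in (H3). There are $\alpha\in(0,1/4]$ and $C$, depending only on $\Gamma$ and $k_1,\dots,k_p$, such that*
$$\|\Pi(g)-\Pi(\bar g)\|_{\alpha,I_0}\le C\|g-\bar g\|_{\alpha,I_0}$$
*for all $g,\bar g$ and all intervals $I_0\subset[0,1]$.*

**Proof:** See Appendix A.

#### Optimality of the constrained estimator

Fix $j$, a point $t\in(0,1)$ and an integer $0\le\nu<k_j$. The local modulus of continuity is
$$\omega(\sigma)=\sup\big\{|b^{(\nu)}(t)-\beta_j^{(\nu)}(t)|:\ b\in\mathcal F_j,\ \|b-\beta_j\|_2\le\sigma\big\}.$$
It involves no coefficient other than $\beta_j$. Write $\|Z\|_{P,q}=(E|Z|^q)^{1/q}$.

**Theorem 2.** *Assume (H1)–(H3). There are events $\mathcal E_n$, determined by the design and errors, with the following property. For each $q\ge2$ there is a constant $C$ such that $P(\mathcal E_n^c)\le Cn^{-q}$ and, for all $n$ and all $\beta\in\mathcal F$:*

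*(a) For every interval $I\subset[0,1]$,*
$$\Big\|1_{\mathcal E_n}\int_I(\hat\beta-\beta)\Big\|_{P,q}\le C\sqrt{|I|/n}.$$

*(b) For every $j$, $t$ and $\nu$,*
$$\big\|1_{\mathcal E_n}\{\hat\beta_j^{(\nu)}(t)-\beta_j^{(\nu)}(t)\}\big\|_{P,q}\le C\,\omega(n^{-1/2}).$$

*(c) Suppose that the errors are nondegenerate Gaussian and independent of the design. There is $\bar\beta\in\mathcal F$, differing from $\beta$ only in coordinate $j$, such that every estimator of the functional in (b) has mean absolute error at least $\omega(n^{-1/2})/C$ at $\beta$ or at $\bar\beta$.*

**Proof:** See Appendix B.

*Remark 1:* Suppose that $\beta_j$ is uniformly within $a(h)$ of a polynomial of degree less than $k_j$ on $[t-h,t+h]\subset[0,1]$. Appendix B shows that
$$\omega(n^{-1/2})\le Ch^{-\nu}\{a(h)+(nh)^{-1/2}\}.\tag{4}$$
Local smoothness $s\in(\nu,k_j]$ therefore gives the rate $n^{-(s-\nu)/(2s+1)}$. A stretch on which $\beta_j$ is a polynomial of degree less than $k_j$ gives $n^{-1/2}$. These rates persist when correlated coefficients have jumps or singular parts. In Model II, smooth monotone and convex slopes are estimated at rates $n^{-1/5}$ and $n^{-2/7}$.

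### 2.3 Uncertainty Quantification

Fix $t_0\in(0,1)$. In Model I define $\Omega$ by
$$\Omega(t)\,dt=E\sum_l(\Lambda_i\epsilon_i)_l^2X_{il}X_{il}^T\,1(T_{il}\in dt).$$
In Model II put $\Omega=\operatorname{Var}(\epsilon_i)\Sigma$.

**(H4)** The matrix $\Omega$ is continuous and positive definite at $t_0$. For each $j$, one of the following holds.

- As $x\to0$, $\beta_j^{(k_j-1)}(t_0+x)-\beta_j^{(k_j-1)}(t_0)\sim\gamma_j\operatorname{sgn}(x)|x|^{a_j}$ with $\gamma_j,a_j>0$. We then put $s_j=k_j-1+a_j$.
- Near $t_0$, $\beta_j$ is a polynomial of degree less than $k_j$. We then put $s_j=\infty$.

For a finite value $s$ among the $s_j$, let $\mathcal A=\{j:s_j=s\}$ and $\mathcal R=\{j:s_j<s\}$. Evaluate $\Sigma$ and $\Omega$ at $t_0$, and let $W$ be a two-sided Brownian motion with covariance $\Omega$. Put
$$S=\Sigma_{\mathcal{AA}}-\Sigma_{\mathcal{AR}}\Sigma_{\mathcal{RR}}^{-1}\Sigma_{\mathcal{RA}},\qquad W^s=W_{\mathcal A}-\Sigma_{\mathcal{AR}}\Sigma_{\mathcal{RR}}^{-1}W_{\mathcal R}.$$
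Let $\psi_j$ be the $(k_j-1)$-fold primitive from zero of $\gamma_j\operatorname{sgn}(x)|x|^{a_j}$.

The *limit problem* is to find $u=(u_j)_{j\in\mathcal A}$ on $\mathbb R$, with $\|u\|_{\alpha',[0,1]}<\infty$ for every $\alpha'>0$, and functions $D_j\in C^{k_j-1}(\mathbb R)$, such that in the sense of distributions
$$\mu_j:=(u_j+\psi_j)^{(k_j)}\ge0,\quad D_j\ge0,\quad D_j\mu_j=0,\quad(-1)^{k_j}D_j^{(k_j)}=(Su)_j-(W_j^s)'.\tag{5}$$

**Theorem 3.** *Assume (H1)–(H4). The limit problem almost surely has a unique solution $u$. The processes*
$$u_{n,j}(x)=n^{s/(2s+1)}(\hat\beta_j-\beta_j)\big(t_0+xn^{-1/(2s+1)}\big),\qquad j\in\mathcal A,$$
*converge in distribution to $u$ in $L^2_{\rm loc}$. The convergence is joint over $s$, and the limits for different $s$ are independent. If $a_j=1$ for all $j\in\mathcal A$, then $u$ is stationary, and the variables $u_{n,j}^{(\nu)}(0)$, $\nu<k_j$, converge jointly to $u_j^{(\nu)}(0)$.*

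**Proof:** See Appendix C.

*Remark 2:* Each coefficient behaves as if the smoother coefficients were known and the rougher ones were unrestricted. For example, suppose that $\beta_1$ is monotone with $\beta_1'(t_0)>0$, that $\beta_2$ is convex with $\beta_2''(t_0)>0$, and that $\Lambda_i$ is the true inverse error covariance. Then $\Omega=\Sigma$. The limit of $n^{1/3}(\hat\beta_1-\beta_1)(t_0)$ is Chernoff's law scaled by $\{4\beta_1'(t_0)/\Sigma_{11}\}^{1/3}$. Independently, $\hat\beta_2$ has the convex regression limit with noise variance $(\Sigma^{-1})_{22}$.

The next interval uses the construction of Kuchibhotla, Balakrishnan and Wasserman (2024). It applies in particular to monotone coefficients in Model I and monotone slopes in Model II.

**Corollary 1.** *In Theorem 3, suppose that $a_j=1$ for all $j\in\mathcal A$. Fit the model separately to $K$ disjoint groups of $\lfloor n/K\rfloor$ subjects. For $j\in\mathcal A$, the interval spanned by the $K$ estimates of $\beta_j^{(k_j-1)}(t_0)$ has limiting coverage $1-2^{1-K}$ and length $O_p(n^{-1/(2k_j+1)})$.*

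**Proof:** See Appendix C.

### 2.4 Selection of the Order of the Bernstein Basis

Consider Bernstein polynomials of order $N$ whose $(k_j-1)$th derivatives have nondecreasing Bernstein coefficients in $[L_j^-,L_j^+]$. These are linear constraints of the type used by Ghosal et al. (2022).

The minimum of $Q_n$ over this sieve tends to $\inf_{\mathcal F}Q_n$ as $N\to\infty$. To see this, apply the Bernstein operator to $b_j^{(k_j-1)}$ and integrate. When $k_j=1$, first replace $b_j$ by a continuous monotone function with the same values at the observed times.

The sieve estimator therefore satisfies (3) for every $N$ beyond a data-dependent threshold. Any such choice inherits Theorems 2 and 3, so $N$ need not be tuned to balance bias and variance.

## 3 Discussion

Shape constraints alone make least squares optimal for each coefficient and each true function, even when several coefficients are fitted together.

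The results have several limitations. The constant in Theorem 1 comes from compactness and is not explicit. The constant in Theorem 2 also depends on the bounds $L_j^\pm$. The threshold for $N$ is not quantified, and the weights are not estimated from the same sample. Every coefficient must carry a constraint, although one with a known bound on its $k$th derivative becomes $k$-convex after adding a multiple of $t^k$ (compare Takatsu, Zhang and Kuchibhotla, 2023). Dense functional responses, covariates of other degrees of roughness, and coefficient surfaces are not covered.

## Appendix A: Proof of Theorem 1

We have
$$|I\vee K|\le|I\vee J|+|J\vee K|-|J|\le|I\vee J||J\vee K|/|J|,$$
so $d(I,K)\le d(I,J)d(J,K)$. Hence $w(I)=|I|^{1/2}d(I,I_0)^\alpha$ satisfies
$$(|J|/|I|)^{1/2+\alpha}\le w(J)/w(I)\le(|J|/|I|)^{1/2-\alpha}\qquad(J\subset I).\tag{A1}$$
Let $\|v\|_{BV}$ denote the supremum norm plus the total variation. Integration by parts gives
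$$|\langle g,v1_I\rangle|\le C\|v\|_{BV(I)}\sup_{J\subset I}|g(J)|.\tag{A2}$$
By (2), a difference $v$ of two members of $\mathcal F$ satisfies
$$\|v\|_{BV}+\sum_{j:k_j\ge2}\|v_j'\|_\infty\le C(1+\|v\|_2).\tag{A3}$$

Let $B_i$ be B-splines of order $k$ (degree $k-1$), normalized to sum to one, with supports $S_i$. Each is unimodal with values in $[0,1]$. We use two standard facts, whose constants depend only on $k$ (DeVore and Lorentz, 1993, Chapter 5).

- **(S1)** If $u=\sum c_iB_i$, then $|c_i|\le C\sup|u|$, the supremum being over the longest knot interval in $S_i$. By equivalence of norms on polynomials,
$$|c_i|\le C|S_i|^{-1}\sup_{J\subset S_i}|u(J)|\le C|S_i|^{-1/2}\|u\|_{L^2(S_i)}.$$
- **(S2)** The Gram matrix of the functions $|S_i|^{-1/2}B_i$ is banded, with spectrum in $[1/C,C]$. Its inverse is therefore uniformly bounded on $\ell^1$ (Demko, 1977).

### Limits of spline spaces

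**Lemma A1.** *Let $V_n$ be the space of splines of order $k$ on a bounded interval with simple interior knots, extended by zero. Let $u_n\in V_n$, and let $\rho_n$ annihilate $V_n$. Suppose that their primitives are continuous and converge locally uniformly to $U$ and $R$, both $1/2$-Hölder on $\mathbb R$. Put $u=U'$ and $\rho=R'$. There are a closed set $Z$ and a bounded function $F$ such that:*

*(a) $u$ is a locally bounded function off $Z$, and $R$ is constant on $Z$.*

*(b) $F(y)-F(x)=\int_x^yu\rho$ if $u,\rho$ are square integrable near $[x,y]$.*

*(c) $\int_Ou\rho=0$ if $O$ is an open interval with ends in $Z\cup\{\pm\infty\}$ and $u,\rho\in L^2(O)$.*

**Proof:** Count the two ends of the $n$th interval as $k$-fold knots. Pass to a subsequence along which the number of knots in each rational open interval converges, possibly to infinity. Let $Z$ be the set of points whose every neighborhood eventually contains at least $k$ knots. Off $Z$ the number of knots is locally bounded, and we may assume that they converge, with multiplicities.

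Let $x<y$ lie in $Z$. A sum of consecutive B-splines rises from zero to one across $k$ knots tending to $x$, and returns to zero across $k$ knots tending to $y$. Testing $\rho_n$ against it gives $R(x)=R(y)$ in the limit.

Let $G$ be a component of $\mathbb R\setminus Z$. Give it the limiting knots, and add a $k$-fold knot at each finite end where they do not accumulate. If exactly $l$ knots $\tau_{n,i}$ tend to $x\in G$, then $\prod_i(t-\tau_{n,i})u_n^{(k)}=0$ near $x$. Thus $(t-x)^lu^{(k)}=0$ there, and $u$ is a spline on $G$ with the stated knots. This proves (a).

On a half-line without knots, $u$ is a polynomial with a $1/2$-Hölder primitive, so it vanishes. Hence $u=\sum c_iB_i$ on $G$. Each $B_i$ is a limit of B-splines formed from knots of $V_n$. These belong to $V_n$ and have variation at most two, so $\int B_i\,dR=0$. Define $F=0$ on $Z$, and
$$F(x)=\sum_ic_i\int_{-\infty}^xB_i\,dR\qquad(x\in G).$$
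At most $k$ terms are nonzero. By (S1), $|c_i|\le C|S_i|^{-1/2}$, and by (A2) the integral is at most $C|S_i|^{1/2}$. So $F$ is bounded. Within $G$ we have $F(y)-F(x)=\int_x^yu\,dR$.

We claim that $F\to0$ at an end $z$ of $G$ if $u,\rho$ are square integrable on the part of $G$ near $z$. There are three cases.

- If knots accumulate at $z$, let $K_x$ be the union of the supports containing $x$. By (S1), $|F(x)|\le C\|u\|_{L^2(K_x)}\|\rho\|_{L^2(K_x)}\to0$.
- If they do not and $z$ is finite, then $F(x)=\int_z^xu\,dR$ near $z$.
- If they do not and $z$ is infinite, then $F=0$ near $z$.

Wherever $R$ is absolutely continuous, $\rho=0$ almost everywhere on $Z$. Summing over the components $G$ now gives (b). For (c), approach each end of $O$ through points of $Z\cap O$ if possible, and otherwise use the claim. ∎

### The linear estimate

A *face space* is a product $V=\prod_jV_j$. Here $V_j$ consists of the splines of order $k_j$ on $[0,1]$ with given simple interior knots. Their $(k_j-1)$th derivative may in addition be required to vanish on the first knot interval, the last, or both.

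**Lemma A2.** *There are $\alpha\in(0,1/4]$ and $C$, independent of the face space $V$ and of $I_0$, such that $\|e\|_{\alpha,I_0}\le C\|g\|_{\alpha,I_0}$ whenever $e\in V$ and $g-\Gamma e$ annihilates $V$.*

**Proof:**

**Step 1: rescaling.** Suppose not, and take counterexamples with $\alpha_n\to0$ and ratio of norms tending to infinity. Choose $I_n$ attaining at least half of the norm of $e_n$. By the multiplicative inequality for $d$, we can normalize so that
$$|e_n(I)|\le w_n(I),\qquad|g_n(I)|\le o(1)\,w_n(I),\qquad|e_n(I_n)|\ge\tfrac12|I_n|^{1/2},$$
where $w_n(I)=|I|^{1/2}d(I,I_n)^{\alpha_n}$.

Put $h_n=|I_n|$. By (A1) and (A2), $|(\Sigma e_n)(I)|\le Cw_n(I)$ and $\|\Xi e_n\|_\infty\le Ch_n^{-\alpha_n}$. Since $d(I,I_n)\ge|I|/h_n$, the residual $r_n=g_n-\Gamma e_n$ satisfies $|r_n(I)|\le Cw_n(I)$.

Map $I_n$ affinely onto $[0,1]$, rescale functions isometrically in $L^2$, and extend them by zero. The interval bounds are preserved. The rescaled $\Xi e_n$ is bounded by $Ch_n^{1/2-\alpha_n}$.

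Along a subsequence the domains converge, and the operators tend to an operator $\Gamma_\infty\ge c$ on the limiting domain. If $\lim h_n>0$, it is a rescaled copy of $\Gamma$. If $h_n\to0$, it is multiplication by a constant matrix. Here we use $\Sigma(t)\ge c$, which follows from (H3) by concentrating test functions at $t$.

**Step 2: end conditions.** Suppose that $V_j$ has a condition on an end interval $J$. This condition says that the spline is orthogonal to the Legendre polynomial of degree $k_j-1$ on $J$. We can therefore subtract from $r_n$ a combination $f_n$ of these polynomials so that $\rho_n=r_n-f_n$ annihilates the full spline spaces.

Testing against the truncated power supported on $J$ bounds the corresponding term of $f_n$ by $Cw_n(J)/|J|$. By (A1), its integral over $I$ is at most
$$Cw_n(I\cap J)\,(|I\cap J|/|J|)^{1/2-\alpha_n}.$$
For fixed $I$ this tends to zero if $J$ shrinks, becomes infinitely long, or escapes to infinity. Otherwise, along a subsequence, the term converges to a Legendre polynomial on a limiting interval. On that interval the limit of $e_{n,j}$ has degree at most $k_j-2$.

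By the Arzelà–Ascoli theorem, the primitives of $e_n$ and $\rho_n$ have subsequential limits $E$ and $R$. Both are $1/2$-Hölder on $\mathbb R$ because $\alpha_n\to0$, and $E(1)\ne E(0)$. Their derivatives satisfy
$$\rho=-\Gamma_\infty e-f,\qquad f\in L^2,\qquad\langle f,e\rangle=0.$$
Write this as $\rho=-\Sigma_\infty e-\phi$, with $\phi\in L^2(\mathbb R)$ and with $\Sigma_\infty\ge c$ extended to a bounded Lipschitz function on $\mathbb R$. The equation holds across the ends of the domain because the primitives are continuous. Lemma A1 supplies $Z_j$ and $F_j$ for each component.

**Step 3: finite energy.** Suppose that $e\in L^2_{\rm loc}(O)$ on an open interval $O$. For $[x,y]\subset O$, Lemma A1(b) gives
$$c\int_x^y|e|^2\le2\sum_j\|F_j\|_\infty+\|\phi\|_2\Big(\int_x^y|e|^2\Big)^{1/2}.$$
Hence $e\in L^2(O)$.

**Step 4: no singular points.** Let $\mathcal S$ be the closed set of points near which $e$ is not an $L^2$ function, and suppose that it is nonempty. There is a bounded open interval $J$ meeting $\mathcal S$ such that, for each $j$, either $\mathcal S\cap J\subset Z_j$ or $\bar J\cap Z_j=\emptyset$. To find it, go through the indices in turn. Whenever a point of $\mathcal S\cap J$ lies outside $Z_j$, shrink $J$ around that point.

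Let $\mathcal A$ and $\mathcal B$ be the indices of the first and second kinds. By Lemma A1(a), $e_{\mathcal B}$ is bounded on $J$. By Step 3, $e\in L^2(O)$ on every component $O$ of $J\setminus\mathcal S$. All but at most two components have both ends in $\mathcal S\cap J$. For these, Lemma A1(c) gives $\int_Oe_{\mathcal A}^T\rho_{\mathcal A}=0$, so
$$\|e_{\mathcal A}\|_{L^2(O)}\le C\big(\|e_{\mathcal B}\|_{L^2(O)}+\|\phi\|_{L^2(O)}\big).$$
Squaring and summing shows that $e,\rho\in L^2(J\setminus\mathcal S)$.

The continuous function $R_{\mathcal A}$ is constant on $\mathcal S\cap J$. It is therefore a primitive of $\rho_{\mathcal A}1_{J\setminus\mathcal S}$, so $\rho_{\mathcal A}\in L^2(J)$. Inverting the $\mathcal{AA}$ block of $\Sigma_\infty$ gives $e_{\mathcal A}\in L^2(J)$. This contradicts $J\cap\mathcal S\ne\emptyset$.

**Step 5: conclusion.** Steps 3 and 4 give $e\in L^2(\mathbb R)$. Lemma A1(c) with $O=\mathbb R$ then gives $0=\langle e,\rho\rangle=-\langle\Gamma_\infty e,e\rangle$. Thus $e=0$, contradicting $E(1)\ne E(0)$. ∎

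### Completion of the proof

The minimizer $\Pi(g)$ exists by (A2), (A3) and weak compactness of the measures in (2). It is unique by strong convexity.

Take a grid of mesh $\delta$ containing $0$ and $1$. Let $\mathcal F^\delta$ be the polyhedron obtained by restricting the measures in (2) to this grid. Moving the mass of each cell $(s_{i-1},s_i]$ to $s_i$ turns $b$ into $b^\delta\in\mathcal F^\delta$. We have $\|b^\delta-b\|_2\le C\delta^{1/2}$ and $\langle g,b^\delta\rangle\to\langle g,b\rangle$. By strong convexity, the minimizer $\Pi^\delta(g)$ over $\mathcal F^\delta$ tends to $\Pi(g)$ in $L^2$.

The direction space of each face of $\mathcal F^\delta$ is a face space. An end condition occurs when the face puts no mass at that end. Along the segment from $g$ to $\bar g$, the inputs whose solution lies in the relative interior of a given face form an interval, because the normal cone is constant there. For two inputs in this interval, the differences satisfy the hypothesis of Lemma A2. Add the resulting bounds along the segment, using continuity of $\Pi^\delta$, and let $\delta\to0$. ∎

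## Appendix B: Proof of Theorem 2

**Lemma B1.** *Let $g$ be random, with a continuous primitive and $\|g(I)\|_{P,q}\le\sigma|I|^{1/2}$ for all $I$. If $1/q<\alpha\le1/4$, then $\big\|\|g\|_{\alpha,I_0}\big\|_{P,q}\le C\sigma$, uniformly in $I_0$.*

**Proof:** Rescale to $I_0=[0,1]$ and extend $g$ by zero if necessary. The sum of $d(J,I_0)^{-q\alpha}$ over dyadic intervals of length $2^l$ is $O(2^{-|l|(q\alpha-1)})$, which is summable over $l\in\mathbb Z$. This proves the bound for the supremum over dyadic intervals. Every interval is, up to end points, a union of dyadic intervals with at most two of each length. Sum over these using (A1). ∎

### Part (a)

**Step 1: empirical terms.** Put $e=\hat\beta-\beta$ and
$$\xi_n(v)=\frac1n\sum_i\epsilon_i^T\Lambda_i\eta_i(v),\qquad\Delta_n(u,v)=\frac1n\sum_i\eta_i(u)^T\Lambda_i\eta_i(v)-\langle\Gamma u,v\rangle.$$
Evaluating these coordinatewise at indicators of intervals, define
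$$M_n(I)=\sup_{J\subset I}|\xi_n(J)|+\sup_{J\subset I,\ J'\subset[0,1]}|\Delta_n(J,J')|.$$
For every $q\ge2$,
$$\|M_n(I)\|_{P,q}\le C_q\sqrt{|I|/n}\qquad(|I|\ge1/n).\tag{B1}$$

In Model I, each entry is a finite sum of empirical processes indexed by functions $Z1(T_l\in J)1(T_{l'}\in J')$. These form VC classes with envelope $H=|Z|1(T_l\in I)$, and $EH^q\le C_q|I|$. Theorem 2.14.1 of van der Vaart and Wellner (1996) bounds the $L^q$ norm of the supremum by $Cn^{-1/2}\|(\mathbb P_nH^2)^{1/2}\|_{P,q}$. Rosenthal's inequality then gives (B1).

In Model II, Gaussian moment bounds give $\|\xi_n(J)\|_{P,q}\le C_q\sqrt{|J|/n}$ and $\|\Delta_n(J,J')\|_{P,q}\le C_q\sqrt{|J||J'|/n}$. Dyadic chaining in each argument gives (B1).

Comparing $Q_n(\hat\beta)$ with $Q_n(\beta)$ and using (A2) and (A3), we obtain
$$\|e\|_2^2\le CM_n([0,1])(1+\|e\|_2)^2+Cn^{-4}.$$
Let $\mathcal E_n=\{M_n([0,1])\le c_0\}$ with $c_0$ small. Its probability bound follows from (B1). We have $\|e\|_2\to0$ in probability, and $\|e\|_{BV}\le C$ on $\mathcal E_n$. In particular, (a) is trivial for bounded $n$. From now on $n$ is large and we work on $\mathcal E_n$.

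Put $g=\xi_n-\Delta_n(e,\cdot)$ and $r=g-\Gamma e$, so that $|g(I)|\le CM_n(I)$. Applying (3) to $\hat\beta+n^{-2}(b-\hat\beta)$ gives
$$\langle r,b-\hat\beta\rangle\le Cn^{-2}(1+\|b-\hat\beta\|_2^2)\qquad(b\in\mathcal F).\tag{B2}$$
Define
$$\hat D_j(s)=c_j-\langle r_j,(\cdot-s)_+^{k_j-1}\rangle/(k_j-1)!,$$
with $c_j$ chosen so that $\inf_{[0,1]}\hat D_j=0$. Let $\hat\mu_j$ be the measure representing $\hat\beta_j$ in (2). Varying only this measure in (B2) gives
$$\hat D_j\ge0,\qquad\int\hat D_j\,d\hat\mu_j\le Cn^{-2}.\tag{B3}$$

**Step 2: removal of scales below $1/n$.** Since $g$ may have atoms, we replace it by a function $\tilde g$.

If $k_j\ge2$, let $\tilde g_j$ be the average of $g_j$ on each of $n$ equal cells. Integration by parts gives $|\langle\tilde g_j-g_j,v\rangle|\le C\zeta\|v'\|_\infty$, where $\zeta$ is the mean of $M_n$ over the cells. By (B1), $\|\zeta\|_{P,q}\le C_q/n$.

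If $k_j=1$, let $\lambda=1+\|\Gamma e\|_\infty$ and put
$$\tilde D(s)=\inf_{y\in[0,1]}\{\hat D_j(y)+\lambda|y-s|\},\qquad\tilde g_j=\tilde D'+(\Gamma e)_j.$$
Then $\tilde g_j$ is bounded and $0\le\tilde D\le\hat D_j$. For $b\in\mathcal F_j$ with measure $\mu$, (B3) gives
$$\langle\tilde D',b-\hat\beta_j\rangle=\int\tilde D\,d(\hat\mu_j-\mu)\le Cn^{-2}.$$
Up to a constant, the primitives of $g_j$ and $\tilde g_j$ differ by
$$\hat D_j(s)-\tilde D(s)\le\sup_{h>0}\big\{CM_n([s-h,s+h]\cap[0,1])-h\big\}_+.$$
In $L^q$, the range $h\le1/n$ contributes $O(1/n)$. By (B1) and $(x-h)_+\le x^3/h^2$, the range $2^l/n\le h\le2^{l+1}/n$ contributes $O(2^{-l/2}/n)$. The total is $O(1/n)$.

In both cases, for all intervals $I$ and all $q$,
$$\|1_{\mathcal E_n}\tilde g(I)\|_{P,q}\le C_q\sqrt{|I|/n}.\tag{B4}$$

**Step 3: stability.** Let $\tilde b=\Pi(\Gamma\beta+\tilde g)$ and $v=\tilde b-\hat\beta$. The optimality of $\tilde b$, (B2), (A3) and Step 2 give
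$$c\|v\|_2^2\le\langle\tilde g-\Gamma e,v\rangle\le Cn^{-2}(1+\|v\|_2^2)+C\zeta(1+\|v\|_2).$$
Hence $1_{\mathcal E_n}\|v\|_2$ is $O(n^{-1/2})$ in every $L^q$. Since $\beta=\Pi(\Gamma\beta)$, Theorem 1 yields
$$|e(I)|\le|I|^{1/2}\big(\|v\|_2+C\|\tilde g\|_{\alpha,I}\big).$$
Lemma B1 and (B4) prove (a) for large $q$, and hence for all $q$.

### Part (b)

Put $\theta(b)=b^{(\nu)}(t)$. Apply the following lemma with $\sigma=n^{-1/2}$ to the function equal to $\hat\beta_j$ on $\mathcal E_n$ and to $\beta_j$ otherwise. Its use of an extremal perturbation follows Donoho (1994).

**Lemma B2.** *If $b\in\mathcal F_j$ is random and $\|(b-\beta_j)(I)\|_{P,q}\le K\sigma|I|^{1/2}$ for all $I$, then*
$$\|\theta(b-\beta_j)\|_{P,q}\le C(1+K)\,\omega(\sigma),$$
*where $C$ depends only on $k_j$.*

**Proof:** First suppose that $b,\beta_j\in\mathcal F_j^\delta$, for a grid containing $t$. For $s\ge0$, let $v_s$ maximize $s\theta(v)-\|v\|_2^2/2$ over $\mathcal F_j^\delta-\beta_j$.

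As in Appendix A, this deterministic path is continuous and piecewise affine. Its derivative $\kappa_s$ lies in a face space and represents $\theta$ on that space. Consequently
$$\tau(s):=\theta(v_s)=\int_0^s\|\kappa_y\|_2^2\,dy.$$
The optimality condition for $v_s$ gives
$$\|v_s\|_2^2\le s\tau(s),\qquad\theta(b-\beta_j)\le\tau(s)+\langle v_s,b-\beta_j\rangle/s.\tag{B5}$$

Expand $\kappa_s=\sum_iz_i|S_i|^{-1/2}B_i$ in the full spline space with the knots of its face. On that space, $\langle\kappa_s,\cdot\rangle$ equals $\theta$ plus multiples of at most two end conditions. Each of these three functionals involves one knot interval. So the Gram matrix maps $z$ to a vector with at most $3k_j$ nonzero entries. By (S2), $\sum|z_i|\le C\|\kappa_s\|_2$.

Each $B_i$ is an average of indicators of subintervals of $S_i$. Hence $\|\langle\kappa_s,b-\beta_j\rangle\|_{P,q}\le CK\sigma\|\kappa_s\|_2$. Integrating and using the Cauchy–Schwarz inequality gives
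$$\|\langle v_s,b-\beta_j\rangle\|_{P,q}\le CK\sigma\sqrt{s\tau(s)}.$$

If $\tau\equiv0$, then (B5) gives $\theta(b-\beta_j)\le0$. Otherwise choose $s$ with $s\tau(s)=\sigma^2$. Then $\|v_s\|_2\le\sigma$, so $\tau(s)\le\omega(\sigma)$. By (B5), the positive part of $\theta(b-\beta_j)$ has $L^q$ norm at most $(1+CK)\tau(s)$. Repeat the argument with $-\theta$.

In general, replace $b,\beta_j$ by $b^\delta,\beta_j^\delta$. Since $t$ is a grid point, this changes each function by at most $\delta'=C\delta^{1/2}$, both in $L^2$ and in $\theta$. The hypothesis holds with $K\sigma+2\delta'$ in place of $K\sigma$. By convexity of $\mathcal F_j$, the new modulus is at most $(1+\delta'/\sigma)\omega(\sigma)+\delta'$. Let $\delta\to0$. ∎

### Part (c) and inequality (4)

Choose $\bar\beta_j$ attaining at least half of $\omega(n^{-1/2})$. The Kullback–Leibler divergence between the two samples is at most $Cn\|\bar\beta_j-\beta_j\|_2^2\le C$. The two-point bound proves (c).

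For (4), let $f$ be $k$-convex on $[-1,1]$. On $[-1/2,1/2]$, the monotone function $f^{(k-1)}$ lies between its averages against smooth bumps supported to the left and to the right. Integration by parts bounds these averages by $C\|f\|_2$. Taylor's formula and equivalence of norms on polynomials then give $|f^{(\nu)}(0)|\le C\|f\|_2$ for all $\nu<k$. Apply this, after rescaling, to $b-P$ and $\beta_j-P$, where $P$ is the approximating polynomial. ∎

## Appendix C: Proofs of Theorem 3 and Corollary 1

Fix $s$ and put $h=n^{-1/(2s+1)}$. For all $p$ components let $u_n(x)=\sqrt{nh}\,e(t_0+hx)$. Let $U_n(x)$, $W_n(x)$ and $R_n(x)$ be $\sqrt{n/h}$ times the signed integrals of $e$, $\xi_n$ and $r$ from $t_0$ to $t_0+hx$.

**Step 1: tightness.** By Theorem 2(a) and Kolmogorov's criterion, $U_n$ is tight for locally uniform convergence. By Fatou's lemma and Lemma B1, every limit $U$ has $\|U'\|_{\alpha',[0,1]}<\infty$ for all $\alpha'>0$.

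Lyapunov's theorem, with (B1) for tightness, gives $W_n\Rightarrow W$. For two scales $h\ll h'$ the cross-covariances are $O(\sqrt{h/h'})$. The Brownian limits for different $s$ are therefore independent.

**Step 2: the residual.** We show that, locally uniformly,
$$R_n=W_n-\Sigma(t_0)U_n+o_p(1).\tag{C1}$$
By (A2), freezing $\Sigma$ at $t_0$ costs $O_p(h)$. Theorem 2(a) and Lemma B1 give $\|\Xi e\|_\infty=O_p(n^{-1/2})$, so this term costs $O_p(h^{1/2})$.

It remains to show that $\Delta_n(e,1_I)=o_p(\sqrt{h/n})$, uniformly over $I\subset I^*=[t_0-Kh,t_0+Kh]$, for fixed $K$. If $k_j\ge2$, consistency and (2) give $\|e_j\|_{BV}=o_p(1)$. Together with (B1), this settles Model II.

In Model I, terms involving one observation time are bounded by $\|e\|_{BV(I^*)}O_p(\sqrt{h/n})$. Here $\|e\|_{BV(I^*)}=o_p(1)$. For monotone components this follows from consistency and continuity of $\beta_j$ at $t_0$.

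For terms involving two different times, divide the range of the argument of $e$ into $M$ equal cells. The pair densities are bounded, so the proof of (B1) bounds the supremum for one cell by $C\sqrt{h/(Mn)}$ in $L^4$, for large $n$. The maximum over cells is then at most $CM^{-1/4}\sqrt{h/n}$ in $L^4$. On $\mathcal E_n$, the $BV$ norms of $e$ on the cells sum to at most $C(1+M\|e\|_2)$. Let $n\to\infty$ and then $M\to\infty$. This proves (C1).

**Step 3: limits solve (5).** Pass to a subsequence and an almost sure representation, with limits $U$, $W$ and $R=W-\Sigma(t_0)U$. Let $\mu_{n,j}$ be the $k_j$th derivative of $\sqrt{nh}\,\hat\beta_j(t_0+hx)$, and put
$$D_{n,j}(x)=\sqrt{n/h}\;h^{1-k_j}\hat D_j(t_0+hx).$$
Then $(-1)^{k_j}D_{n,j}^{(k_j)}=-R_{n,j}'$. By (B3), $D_{n,j}\ge0$ and $\int D_{n,j}\,d\mu_{n,j}\le C/n$.

Call $x$ *charged* if $\liminf\mu_{n,j}(O)>0$ for every neighborhood $O$ of $x$. For a charged point there are $x_n\to x$ with $D_{n,j}(x_n)\to0$. The function $D_{n,j}$ is determined by $R_{n,j}$ up to a polynomial of degree less than $k_j$. If $k_j$ distinct points are charged, interpolation therefore shows that $D_{n,j}$ converges locally uniformly. Its limit $D_j\in C^{k_j-1}$ is nonnegative, vanishes at every charged point, and satisfies $(-1)^{k_j}D_j^{(k_j)}=-R_j'$. There are three cases.

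- If $s_j<s$, (H4) shows that the $k_j$th derivative of the rescaled $\beta_j$ gives diverging mass to each open interval. The contribution of $u_{n,j}$ against a smooth bump stays bounded. Every point is thus charged, so $D_j=0$ and $R_j=0$.
- If $s_j=s$, then $\mu_{n,j}\to\mu_j=(U_j'+\psi_j)^{(k_j)}$ vaguely, and every point of its support is charged. The support is infinite. Otherwise $U_j'+\psi_j$ would be a polynomial of degree less than $k_j$ on a half-line. Then $|U_j(x)|$ would grow like $x^{s+1}$, contrary to Step 1.
- If $s_j>s$, apply Theorem 2(b) and (4) with bandwidth $Mh$. This gives $\limsup\|1_{\mathcal E_n}u_{n,j}(x)\|_{P,2}\le CM^{-1/2}$, locally uniformly in $x$. Since $M$ is arbitrary, $U_j=0$.

Eliminating $U_{\mathcal R}$ from $R=W-\Sigma(t_0)U$ gives $R_{\mathcal A}=W^s-SU_{\mathcal A}$. So $u=U_{\mathcal A}'$ solves the limit problem.

**Step 4: uniqueness.** Let $(u,D)$ and $(\bar u,\bar D)$ be solutions with the same $W^s$. Let $\chi(x)=\chi_0(x/L)$, where $\chi_0\ge0$ is smooth, supported in $(-1,1)$, and equal to one on $[-1/2,1/2]$. On $[-L,L]$ put
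$$g_j=\{S(u+\psi)\}_j-(-1)^{k_j}(\chi D_j)^{(k_j)},$$
and define $\bar g$ in the same way. For every $b$ with $k_j$-convex components,
$$\langle g-S(u+\psi),\,b-u-\psi\rangle=-\sum_j\int\chi D_j\,db_j^{(k_j-1)}\le0.$$
Thus $u+\psi=\Pi(g)$ and $\bar u+\psi=\Pi(\bar g)$ on $[-L,L]$, for the operator $S$ and sufficiently wide bounds $L_j^\pm$. By scaling, the constants $\alpha$ and $C$ in Theorem 1 do not depend on $L$.

Let $H_j=D_j-\bar D_j$ and $\alpha'=\alpha/2$. By (5),
$$g_j-\bar g_j=(-1)^{k_j}\{(1-\chi)H_j\}^{(k_j)},$$
which vanishes on $[-L/2,L/2]$. The growth condition gives $|H_j^{(i)}|\le CL^{k_j-i-1/2+\alpha'}$ on $[-L,L]$ for $i<k_j$. Hence
$$g-\bar g=(1-\chi)S(u-\bar u)+O(L^{-1/2+\alpha'}).$$
Every interval $I\subset[-L,L]$ not contained in $[-L/2,L/2]$ has $d(I,[0,1])\ge cL$. By (A1) and (A2),
$$\|g-\bar g\|_{\alpha,[0,1]}\le CL^{\alpha'-\alpha}\longrightarrow0.$$
Theorem 1 now gives $u=\bar u$.

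**Step 5: convergence.** Couple two subsequential limits to be conditionally independent given $W^s$. By Step 4 they coincide. So the limit is a function of $W^s$, and the whole sequence converges. Independence across $s$ follows from Step 1.

When $k$-convex functions converge as distributions, they converge in $L^2_{\rm loc}$. Their derivatives of order less than $k$ also converge at every continuity point of the limiting derivative.

If all $a_j=1$ on $\mathcal A$, then $k_j=s$ and $\psi_j(x)=\gamma_jx^s/s!$. The limit problem is then translation invariant, and uniqueness makes $u$ stationary. Since $\mu_j$ has only countably many atoms, stationarity implies that it almost surely has none at zero. This completes the proof of Theorem 3. ∎

**Proof of Corollary 1.** The map $u(x)\mapsto(-1)^su(-x)$ preserves the limit problem in law. So $u_j^{(s-1)}(0)$ is symmetric. We show that it has no atom at zero.

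If it had one, stationarity and Fubini's theorem would show that, with positive probability, $u_j^{(s-1)}$ vanishes on a set of positive measure. At almost every point of this set, $(u_j+\psi_j)^{(s-1)}$ has derivative $\gamma_j>0$. Such a point lies in the support of $\mu_j$, so $D_j$ vanishes there.

Consequently $D_j^{(s-1)}$ also vanishes on a set of positive measure. By (5), the nondegenerate Brownian motion $W_j^s$ agrees on that set with a locally Lipschitz function. This has probability zero, since Brownian motion is almost surely not approximately differentiable at almost every point.

Each of the $K$ independent estimates therefore falls on either side of the target with probability tending to $1/2$. The interval misses the target with probability tending to $2^{1-K}$. Its length follows from Theorem 3. ∎
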